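\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lm}[theo]{Lemma}

\newcommand{\G}{\Gamma}
\newcommand{\id}{\mathrm{id}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Ball}{\mathrm{Ball}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Random walks on free Burnside groups]{Random walks on free Burnside groups: rapid decay, central limit theorem and differentiability of the entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a free Burnside group of large odd exponent. We prove that $\G$ has the rapid decay property. For random walks on $\G$ with bounded increments we prove a central limit theorem, identify the Poisson boundary, and show that the entropy and the rate of escape are continuously differentiable, with derivatives given by covariances. All these results come from a polynomial bound on the number of points visited by quasi-geodesics with given endpoints.
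\end{abstract}

\maketitle

\section{Introduction}

Consider a finitely generated group $\G$ with word length $|\cdot|$, a finitely supported probability measure $\mu$ on $\G$, and the random walk $(Z_n)$ whose increments have law $\mu$. Write $\mu^n$ for the law of $Z_n$ and $H$ for Shannon's entropy. By subadditivity, the limits
\[
h(\mu):=\lim_{n\to\infty}\frac1n H(\mu^n),\qquad
\ell(\mu):=\lim_{n\to\infty}\frac1n \EE|Z_n|
\]
exist. They are the \emph{asymptotic entropy} and the \emph{rate of escape}. The first goes back to Avez \cite{Av}, and it vanishes exactly when the Poisson boundary is trivial \cite{De,KV}.

How do these numbers depend on $\mu$? On hyperbolic groups, the entropy was shown to be continuous by Erschler and Kaimanovich \cite{EK}, Lipschitz by Ledrappier \cite{Le}, differentiable among symmetric measures by Mathieu \cite{Ma}, and analytic by Gou\"ezel \cite{Go}. Mathieu expressed the derivative as a covariance, which ties the question to the central limit theorem \cite{Bj,BQ}. Mathieu and Sisto \cite{MS} then derived both the central limit theorem and differentiability from \emph{deviation inequalities}, and proved these for acylindrically hyperbolic groups. Continuity of the entropy is known for several other classes of groups; see Silva \cite{Si,Si2}.

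The proofs of these limit theorems rely on loxodromic isometries of a hyperbolic space. Free Burnside groups are the classical nonamenable groups that have none. The group $B(m,N)$ is the quotient of the free group of rank $m\ge2$ by all $N$th powers. For large odd $N$ it is infinite \cite{NA}, and Adian \cite{Ad} showed that the return probability of its simple random walk decays exponentially. All its elements have finite order, and its asymptotic cones have no cut points \cite{DS}, so it has no Morse geodesic ray. Even the continuity of the entropy on $B(m,N)$ was unknown. Silva asks for it in \cite[Section 1.2]{Si}, and singles out the case of a fixed finite support.

We show that the conclusions of \cite{Ma} hold on $B(m,N)$ for all large odd $N$, without any symmetry assumption. The walk satisfies a nondegenerate central limit theorem (Theorem \ref{th:clt}). The functions $\ell$ and $h$ are $C^1$, with the expected derivatives (Theorem \ref{th:diff}). Silva's question has a positive answer as soon as the limit measure has a logarithmic moment (Theorem \ref{th:cont}). The Poisson boundary is a space of geodesic rays (Theorem \ref{th:bdry}).

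Behind these statements are two inequalities. One is an exponential deviation inequality (Theorem \ref{th:dev}). The other is the \emph{rapid decay property} of Haagerup \cite{Ha} and Jolissaint \cite{Jo}, which we establish for $B(m,N)$ in Theorem \ref{th:rd}. To our knowledge, no infinite finitely generated group of finite exponent was known to have this property. The closest results we know are rapid decay for infinitely presented classical small cancellation groups, due to Arzhantseva and Dru\c tu \cite{AD}, and the product set estimates of Coulon and Steenbock in Burnside groups \cite{CS}.

Both inequalities follow from a substitute for the Morse lemma (Theorem \ref{th:count}). Quasi-geodesics with the same endpoints can be far apart in $B(m,N)$, but we show that together they visit only polynomially many points. The proof uses a few standard facts from Ol'shanskii's book \cite{Ol}, listed in Section \ref{sec:input}.

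Several questions remain. We treat only the word metric of the free generators, and we have not tried to make the exponent small. We do not address regularity beyond $C^1$, or Silva's question for limit measures with infinite logarithmic moment.

\section{Definitions and results}

\subsection{Definitions}

From now on $\G=B(m,N)$, where $m\geq2$ and $N$ is odd and larger than an absolute constant fixed in Section \ref{sec:input}. Let $\mathcal A$ be the set of free generators and their inverses, and let $d$ be the distance in the corresponding Cayley graph. Set $|x|=d(\id,x)$. The closed ball $\Ball(x,r)$ has at most $(2m+1)^r$ points. A \emph{path} $q$ of length $|q|=L$ is a sequence of vertices $q(0),\dots,q(L)$ in which consecutive terms are neighbours.

Let $S$ be a finite subset of $\G$ that generates a nonamenable subgroup. By \cite{Ad}, any finite generating set of $\G$ will do. Let $\cP(S)$ be the open simplex of probability measures with support $S$. For $\mu\in\cP(S)$, let $X_1,X_2,\dots$ be independent with law $\mu$, and set $Z_n=X_1\cdots X_n$. We denote by $\theta$ the shift on the sequence of increments. The Green function and the (possibly nonsymmetric) Green distance are
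\[
G(x):=\sum_{n\ge0}\mu^n(x),\qquad d_G(\id,x):=\log G(\id)-\log G(x).
\]
A function $\nu:S\to\mathbb R$ is \emph{centered} if $\sum_a\nu(a)\mu(a)=0$. In that case we set
\[
M_n:=\sum_{j=1}^n\nu(X_j).
\]

\subsection{Limit theorems and regularity}

\begin{theo}\label{th:clt}
Let $\mu\in\cP(S)$ and let $\nu$ be centered. Let $(Q_n,\bar Q)$ be one of the pairs
\[
\bigl(|Z_n|,\ \ell(\mu)\bigr),\qquad \bigl(-\log\mu^n(Z_n),\ h(\mu)\bigr),\qquad \bigl(d_G(\id,Z_n),\ h(\mu)\bigr).
\]
Then $n^{-1/2}(Q_n-n\bar Q,\,M_n)$ converges in law to a centered Gaussian vector, and the covariance matrices converge too. The first coordinate of the limit has positive variance.
\end{theo}

\begin{theo}\label{th:diff}
The functions $\ell$ and $h$ are of class $C^1$ on $\cP(S)$. Let $(\mu_\lambda)$ be a curve in $\cP(S)$, differentiable at $0$, and let $\nu=\frac{d}{d\lambda}\big|_{\lambda=0}\log\mu_\lambda$. Then, with the right-hand sides computed for $\mu=\mu_0$,
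\[
\frac{d}{d\lambda}\Big|_{\lambda=0}\ell(\mu_\lambda)=\lim_{n\to\infty}\frac1n\EE\bigl[|Z_n|M_n\bigr],
\qquad
\frac{d}{d\lambda}\Big|_{\lambda=0}h(\mu_\lambda)=\lim_{n\to\infty}\frac1n\EE\bigl[d_G(\id,Z_n)M_n\bigr].
\]
\end{theo}

In the next statement the supports are arbitrary.

\begin{theo}\label{th:cont}
Let $\mu$ be a probability measure on $\G$ with $H(\mu)<\infty$ and $\sum_x\mu(x)\log(1+|x|)<\infty$. If probability measures $\mu_k$ converge pointwise to $\mu$ and $H(\mu_k)\to H(\mu)$, then $h(\mu_k)\to h(\mu)$.
\end{theo}

Say that a geodesic ray $g$ \emph{follows} the walk if $d(Z_n,g)=o(n)$. A ray is described by its origin and its label in $\mathcal A^{\mathbb N}$. We fix an order on $\mathcal A$.

\begin{theo}\label{th:bdry}
Let $\mu\in\cP(S)$. Almost surely, for every $x\in\G$, the geodesic rays from $x$ that follow the walk form a nonempty compact set, and each of them satisfies $d(Z_n,g)=O(\log n)$. Let $\xi_x$ be the lexicographically first of their labels. Then $(\mathcal A^{\mathbb N})^\G$, equipped with the translation action and the law of $\xi=(\xi_x)_{x\in\G}$, is the Poisson boundary of the walk.
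\end{theo}

If $g$ follows the walk, then $g'$ does so if and only if $d(g(t),g'(t))=o(t)$. Thus knowing $\xi$ amounts to knowing one geodesic ray up to sublinear error.

\subsection{Rapid decay and deviations}

\begin{theo}\label{th:rd}
The group $\G$ has the rapid decay property: there are constants $C$ and $s$ such that, for every $r\ge0$, every function $f$ supported in $\Ball(\id,r)$ and every $g\in\ell^2(\G)$,
\[
\|f*g\|_2\le C(1+r)^s\|f\|_2\|g\|_2 .
\]
\end{theo}

\begin{theo}\label{th:dev}
For every compact subset $\mathcal K$ of $\cP(S)$ there are $C,c>0$ such that, for all $\mu\in\mathcal K$, $0\le k\le n$ and $r\ge0$,
\[
\PP\bigl[\text{some geodesic from $\id$ to $Z_n$ misses }\Ball(Z_k,r)\bigr]\le Ce^{-cr}.
\]
\end{theo}

\subsection{Heuristics}

Call a path $q$ \emph{taut} if $|i-j|\le 3\,d(q(i),q(j))$ for all $i,j$. Such paths arise from nearest point projections, in any graph.

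\begin{lm}\label{lm:proj}
Let $z$ be a vertex of a geodesic $g$ that is nearest to $w$. A geodesic from $w$ to $z$, continued along $g$ in either direction, is taut.
\end{lm}

\begin{proof}
If $u$ is on the first geodesic and $v$ is on $g$, then $d(u,z)\le d(u,v)$. Hence $d(z,v)\le2d(u,v)$.
\end{proof}

So in every triangle there is a point that lies on a taut path between any two of the three vertices. If few points lie on taut paths with given endpoints, this point can play the part of the center of a tripod.

In $\G$, the defining relations $A^N$ draw circles of all sizes. Seen at a single scale and with a fixed finite precision, the Cayley graph looks like a tree of such circles, in which two circles never share a long arc. A taut path can therefore leave a geodesic only by going around a circle that the geodesic already determines. This leaves boundedly many choices at each scale. There are logarithmically many scales, which suggests the following statement.

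Set $K=401$. For $x,y\in\G$ and $r,r'\ge0$, let $\cH(x,y;r,r')$ be the set of points $z$ that lie on some taut path from $\Ball(x,r)$ to $\Ball(y,r')$ and satisfy $d(z,x)\ge Kr$ and $d(z,y)\ge Kr'$.

\begin{theo}\label{th:count}
There are constants $C$ and $p$ such that, for all $x,y,r,r'$,
\[
\#\cH(x,y;r,r')\le C\bigl(1+d(x,y)+r+r'\bigr)^p .
\]
\end{theo}

The endpoints range over exponentially many positions, but the bound is polynomial. This is what will let us use the exponential decay of $\mu^n$. Theorem \ref{th:count} is proved in Section \ref{sec:count}, and the later sections use only its statement.

\section{Proof of Theorem \ref{th:count}}\label{sec:count}

\subsection{Geometric input}\label{sec:input}

We use the presentation of $\G$ from \cite[\S\S18--19]{Ol}. Its relators are the words $A^N$, where $A$ ranges over a set of words called periods. A \emph{circle} is a closed path in the Cayley graph labelled by such a relator. Its \emph{rank} is $|A|$, so a circle $c$ has rank $|c|/N$. We call two circles distinct if their vertex sets differ.

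By a \emph{diagram} we mean a disc van Kampen diagram over this presentation, and by a \emph{cell} a face labelled by a relator. As in \cite{Ol}, auxiliary $0$-cells and $0$-edges are allowed. They do not count in lengths, and they let us regard the regions cut out below as discs. Once a base point is placed, the labels map a diagram into the Cayley graph, and the contour of each cell is sent to a circle.

The theory involves parameters $\beta,\gamma,\eps,\zeta,1/N$, each of which only has to be small enough in terms of the previous ones \cite[\S15]{Ol}. We fix them so that, in addition,
\[
\beta\le10^{-7},\quad \gamma\le10^{-9}\beta,\quad \eps\le\gamma/10,\quad \zeta\le\eps/10,\quad 1/N\le\zeta .
\]
We shall need the notions of \emph{A-map}, \emph{contiguity submap} and \emph{smooth section of rank $k$} only through the following facts. All references in the list are to \cite{Ol}.

\begin{itemize}
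\item[(O1)] (\S14, Lemmas 15.1 and 15.3.) A disc submap of an A-map is an A-map. A contiguity submap of a cell $\Pi$ to a section $q$ of the contour is a disc submap that does not contain $\Pi$. Its contour consists of a subpath $u$ of $\partial\Pi$, a subpath $s$ of $q$, and two \emph{side arcs} joining their ends. Its \emph{degree} is $|u|/|\partial\Pi|$. In an A-map, each side arc has length at most $\zeta|\partial\Pi|$, and $u$ is a smooth section of the contiguity submap.

\item[(O2)] (Corollary 16.1.) Suppose that an A-map has at least one cell, and that its contour is divided into at most four sections. Then some cell has disjoint contiguity submaps to these sections, at most one for each, whose degrees add up to more than $1-\gamma$.

\item[(O3)] (Theorem 17.1 and Corollary 17.1.) If an A-map has contour $qt$ with $q$ smooth, then $(1-\beta)|q|\le|t|$. Every cell $\Pi$ of an A-map $\Delta$ satisfies $(1-\beta)|\partial\Pi|\le|\partial\Delta|$.

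\item[(O4)] (Definition of smoothness and Lemma 15.1.) Let $q$ be smooth of rank $k$. A subpath of $q$ that lies on the contour of a submap is smooth of rank $k$ in that submap. If a contiguity submap of a cell to $q$ has degree at least $\eps$, then its arc $s$ satisfies $|s|<(1+\gamma)k$.

\item[(O5)] (\S13, Lemmas 19.4 and 19.5.) Reduced diagrams are A-maps. In a diagram that is not reduced, two cells of equal rank can be replaced with cells of smaller rank, without changing the contour. Suppose that a section $q$ of a reduced diagram runs without backtracking along a circle $c$ of rank $k$. Then $q$ is smooth of rank $k$, unless some cell is \emph{compatible} with $q$. Such a cell is mapped onto $c$. It can be replaced with cells of smaller rank, at the cost of changing $q$ into another such path along $c$ with the same endpoints.
\end{itemize}

The two replacements in (O5) leave all other cells in place. Since each inserts only cells of smaller rank, any sequence of them terminates. We also note that, by (O1) and (O3), the arcs of a contiguity submap of $\Pi$ satisfy
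\begin{equation}\label{eq:arc}
|s|\ge(1-\beta)|u|-2\zeta|\partial\Pi| .
\end{equation}

\subsection{Circles}

We first show that a smooth section is of almost no help in enclosing a large cell.

\begin{lm}\label{lm:rel}
Let $\Delta$ be an A-map with contour $qt$, where $q$ is smooth of rank $k$. Then every cell $\Pi$ of $\Delta$ satisfies
\[
(1-\beta)|\partial\Pi|\le(1+6\gamma)|t|+2k .
\]
\end{lm}

\begin{proof}
We use induction on the number of cells. Let $\pi$ be the cell given by (O2) for the sections $q$ and $t$, and let $P=|\partial\pi|$. Denote by $u_q,s_q$ and $u_t,s_t$ the arcs of its contiguity submaps, giving length $0$ to those that are absent.

Suppose that the submap to $q$ is present. Applying (O3) to its union with $\pi$ gives $(1-\beta)|s_q|\le P-|u_q|+2\zeta P$. Together with (\ref{eq:arc}), this yields $|u_q|\le0.51P$. So in all cases the submap to $t$ is present and $|u_t|\ge0.48P$. By (\ref{eq:arc}),
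\[
|s_t|\ge P/3 .
\]
Moreover $|s_q|\le2k+2\eps P$. This follows from (O4) if $|u_q|\ge\eps P$, and otherwise from (O3) applied to the contiguity submap.

Let $E$ be the union of $\pi$ and its contiguity submaps. Its contour consists of $s_t$, $s_q$ and one or two connecting paths. These are made of side arcs and of the uncovered parts of $\partial\pi$, so their total length is at most $(\gamma+4\zeta)P$. Hence
\[
|\partial E|\le|s_t|+2k+2\gamma P\le(1+6\gamma)|t|+2k .
\]
If $\Pi$ lies in $E$, we conclude by (O3).

Otherwise $\Pi$ lies in a submap cut off by a connecting path. That submap has fewer cells than $\Delta$. Its contour consists of a subpath of $q$ and a path of length at most $|t|-|s_t|+2\gamma P\le|t|$, so the induction hypothesis applies.
\end{proof}

It follows that distinct circles cannot be close to each other at two distant places.

\begin{lm}\label{lm:sep}
Let $c$ and $c'$ be distinct circles. If $x,y\in c$ are both within distance $a$ of $c'$, then
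\[
d(x,y)\le3a+2\beta|c|+2|c'|/N .
\]
\end{lm}

\begin{proof}
Suppose not, and let $k=|c'|/N$. Choose $x',y'\in c'$ within distance $a$ of $x$ and $y$ respectively, and geodesics from $x'$ to $x$ and from $y$ to $y'$. Joining these by either arc of $c$ from $x$ to $y$, we obtain two paths $t_1,t_2$ from $x'$ to $y'$. Both have length at most $|c|-d(x,y)+2a$. Therefore
\begin{equation}\label{eq:short}
(1+6\gamma)|t_j|+2k<(1-\beta)|c|,\qquad j=1,2 .
\end{equation}

By (O5), there is a reduced diagram whose contour consists of $t_1$ and a smooth section of rank $k$ along $c'$. By Lemma \ref{lm:rel} and (\ref{eq:short}), all its cells have smaller rank than $c$. Glue a cell $\Pi$ with contour $c$ along the arc of $c$ contained in $t_1$. This replaces $t_1$ with $t_2$ in the contour.

Now perform the replacements of (O5) for as long as possible. The cell $\Pi$ is the only one of maximal rank, and it is not mapped onto $c'$, so it is never removed. We end with an A-map that contains $\Pi$, and whose contour consists of $t_2$ and a smooth section of rank $k$. By (\ref{eq:short}), this contradicts Lemma \ref{lm:rel}.
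\end{proof}

Set $\Lambda=10^6$. For two positions $u,v$ on a closed path $w$, let $d_w(u,v)$ be the length of the shorter arc of $w$ between them. Say that $w$ is \emph{round} if $|w|\ge3$ and $d_w(u,v)\le\Lambda\, d(u,v)$ for all $u,v$.

\begin{lm}\label{lm:round}
Given three vertices of a round path $w$, there is a circle of length at most $2|w|$ that passes within distance $6\gamma\Lambda|w|$ of each of them.
\end{lm}

\begin{proof}
The path $w$ is a simple cycle, so a reduced diagram with contour $w$ has at least one cell. Divide $w$ into sections at the three vertices. Let $\Pi$ be the cell given by (O2), and let $P=|\partial\Pi|$. By (O3), $P\le2|w|$. By (\ref{eq:arc}), the arcs of $w$ that bound the contiguity submaps have total length at least $P/2$.

Let $v$ be one of the complementary arcs of $w$, possibly a single point. By planarity, its ends are joined by two side arcs and an uncovered part of $\partial\Pi$. They are thus at distance at most $2\gamma P$. As $w$ is round,
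\[
\min(|v|,|w|-|v|)\le2\gamma\Lambda P<P/2 .
\]
Since $|w|-|v|\ge P/2$, we get $|v|\le2\gamma\Lambda P$.

Each of the three vertices is an end of a section, so it lies on some such arc $v$. It is therefore within distance $2\gamma\Lambda P+\zeta P\le6\gamma\Lambda|w|$ of the image of $\partial\Pi$.
\end{proof}

\subsection{Counting}

The next lemma says that if we know the ends of a taut path up to an error $\rho$, then we know its middle part up to an error $\rho/2$, after a bounded number of guesses.

\begin{lm}\label{lm:scale}
There is an absolute constant $N_1$ with the following property. For all $x,y\in\G$ and $\rho>0$, there is a set $F(x,y,\rho)$ of at most $N_1$ points such that
\[
d\bigl(q(i),F(x,y,\rho)\bigr)\le\rho/2
\]
whenever $q$ is a taut path of length $L\le800\rho$ from $\Ball(x,\rho)$ to $\Ball(y,\rho)$, and $100\rho\le i\le L-100\rho$.
\end{lm}

\begin{proof}
We may assume that $d(x,y)\le802\rho$, since otherwise there is no such path. Fix a geodesic $g$ from $x$ to $y$.

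\emph{Step 1: The set $F$.} Let $\mathcal N$ be a set of at most $10^9$ vertices of $g$ such that every vertex of $g$ is within $10^{-6}\rho$ of $\mathcal N$. Say that a circle is \emph{anchored} if it has length at most $4000\rho$ and passes within $2\cdot10^{-6}\rho$ of two points of $\mathcal N$ at distance at least $\rho/11$ from each other.

Two distinct circles cannot be anchored at the same pair. Indeed, the first would contain two points at distance at least $\rho/12$, both within $4\cdot10^{-6}\rho$ of the second. Lemma \ref{lm:sep} bounds that distance by $0.002\rho$. So there are at most $10^{18}$ anchored circles. Let $F(x,y,\rho)$ consist of $\mathcal N$ and, on each anchored circle, a $\rho/4$-dense set of at most $16001$ vertices.

Let $q$ and $i$ be as in the statement, and put $z=q(i)$. If $d(z,g)\le\rho/4$ we are done. Assume that $d(z,g)>\rho/4$. We will find an anchored circle within $10^{-6}\rho$ of $z$.

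\emph{Step 2: A closed path through $z$.} Join $q(0)$ and $q(L)$ to $g$ by shortest paths $p_1$ and $p_2$. Each has length at most $\rho$. Let $t$ be the path from $q(0)$ to $q(L)$ that follows $p_1$, then $g$, then $p_2$ backwards. Then $|t|\le804\rho$.

The path $t$ is taut. By Lemma \ref{lm:proj}, we need only check points $u\in p_1$ and $v\in p_2$. For these, $d(u,v)\ge L/3-2\rho\ge64\rho$, and the part of $t$ between them has length at most $d(u,v)+4\rho$. Since $q$ is taut, we also have
\begin{equation}\label{eq:far}
d(z,p_1\cup p_2)\ge 97\rho/3,\qquad\text{and so}\qquad d(z,t)>\rho/4 .
\end{equation}

Among all indices $a\le i\le a'$ of $q$ and $b,b'$ of $t$, choose those that minimize
\[
\Phi:=\Lambda\, d\bigl(q(a),t(b)\bigr)+\Lambda\, d\bigl(q(a'),t(b')\bigr)+(a'-a)+|b'-b| .
\]
Comparison with the common endpoints of $q$ and $t$ shows that $\Phi\le1604\rho$. Choose a geodesic from $q(a)$ to $t(b)$ and one from $q(a')$ to $t(b')$. We call them the left and right \emph{bridges}. Their total length is at most $0.002\rho$.

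Let $w$ be the closed path formed by the two bridges, the part of $q$ between $a$ and $a'$, and the part of $t$ between $b$ and $b'$. Then $|w|\le1604\rho$, and (\ref{eq:far}) gives
\begin{equation}\label{eq:legs}
i-a\ge0.24\rho,\qquad a'-i\ge0.24\rho .
\end{equation}
In particular $a<i<a'$. Since $q(a)\ne q(a')$, we have $|w|\ge3$.

\emph{Step 3: The path $w$ is round.} Let $u,v$ be two positions on $w$. If they belong to the same one of the four pieces, then $d_w(u,v)\le3d(u,v)$. Up to exchanging left and right, four cases remain.

(a) $u=q(j)$ with $j\le i$, and $v=t(l)$. Replacing $(a,b)$ with $(j,l)$ cannot decrease $\Phi$. Hence
\[
\Lambda\, d(u,v)\ge\Lambda\, d(q(a),t(b))+(j-a)+|l-b|\ge d_w(u,v).
\]

(b) $u$ is on the left bridge and $v=t(l)$. Replace $b$ with $l$, and use $d(q(a),v)\le d(q(a),u)+d(u,v)$. This gives
\[
\Lambda\, d(u,v)\ge\Lambda\, d(u,t(b))+|l-b|\ge d_w(u,v).
\]

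(c) $u$ is on the left bridge and $v=q(j)$ with $j\le i$. Replacing $a$ with $j$ gives, in the same way,
\[
\Lambda\, d(u,v)\ge\Lambda\, d(u,q(a))+(j-a)\ge d_w(u,v).
\]

(d) $u$ is on the left bridge, and $v$ is on the right bridge or on $q$ after $z$. Then $u$ is within $0.002\rho$ of $q(a)$, and $v$ is within $0.002\rho$ of some $q(j)$ with $j\ge i$. By (\ref{eq:legs}) and tautness, $d(u,v)\ge0.07\rho\ge|w|/\Lambda$.

\emph{Step 4: Anchoring.} We claim that $w$ contains two vertices of $g$ at distance at least $\rho/10$. Note that
\[
d\bigl(t(b),t(b')\bigr)\ge(a'-a)/3-0.002\rho .
\]
If $t(b)$ and $t(b')$ both lie on $g$, the claim follows from (\ref{eq:legs}). Otherwise one of them lies on $p_1\cup p_2$, and (\ref{eq:far}) gives $a'-a\ge32\rho$. Then $|b'-b|\ge10\rho$, so $w$ contains a subpath of $g$ of length at least $8\rho$. This proves the claim.

Apply Lemma \ref{lm:round} to these two vertices and to $z$. We obtain a circle of length at most $3208\rho$ that passes within $6\gamma\Lambda\cdot1604\rho\le10^{-6}\rho$ of all three. This circle is anchored.
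\end{proof}

\begin{proof}[Proof of Theorem \ref{th:count}]
Let $k_0$ be the least integer with $2^{k_0}\ge1+d(x,y)+r+r'$. Let $z=q(i)$ be a point of $\cH(x,y;r,r')$, where $q$ is a taut path of length $L$ as in the definition. Then $L\le3\cdot2^{k_0}$, $i\ge400r$ and $L-i\ge400r'$. For $0\le k\le k_0$, set
\[
a_k=\begin{cases}i-200\cdot2^k&\text{if }i\ge400\cdot2^k,\\0&\text{otherwise,}\end{cases}
\qquad
b_k=\begin{cases}i+200\cdot2^k&\text{if }L-i\ge400\cdot2^k,\\L&\text{otherwise.}\end{cases}
\]
Thus $b_k-a_k\le800\cdot2^k$, $a_{k_0}=0$ and $b_{k_0}=L$.

By downward induction on $k$, we choose points $x_k$ and $y_k$ within distance $2^k$ of $q(a_k)$ and $q(b_k)$ respectively. If $a_k=0$, then $r\le i/400<2^k$, and we take $x_k=x$. Likewise, if $b_k=L$ we take $y_k=y$.

If $a_{k-1}\ne0$, then both $a_{k-1}-a_k$ and $b_k-a_{k-1}$ are at least $100\cdot2^k$. Lemma \ref{lm:scale}, applied to the part of $q$ between $a_k$ and $b_k$, lets us take $x_{k-1}$ in $F(x_k,y_k,2^k)$. The same holds for $y_{k-1}$ if $b_{k-1}\neq L$.

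So $(x_{k_0},y_{k_0})=(x,y)$, and each pair $(x_k,y_k)$ has at most $(N_1+1)^2$ possible successors, whatever $q$ and $i$ are. Finally $d(z,x_0)\le401$. Therefore
\[
\#\cH(x,y;r,r')\le(2m+1)^{401}(N_1+1)^{2k_0},
\]
which is the required bound with $p=2\log_2(N_1+1)$.
\end{proof}

\section{Proofs of Theorems \ref{th:rd}, \ref{th:dev} and \ref{th:bdry}}

\subsection{Rapid decay}

The passage from centers of triangles to rapid decay is a known argument; see Chatterji and Ruane \cite{CR} and Sapir \cite{Sa}. We give the version that fits Theorem \ref{th:count}.

\begin{proof}[Proof of Theorem \ref{th:rd}]
Write $\cH(a)=\cH(\id,a;0,0)$. Given $a,b\in\G$, let $u$ be a vertex nearest to $\id$ on a geodesic from $a$ to $ab$. Put $v=u^{-1}a$ and $w=u^{-1}ab$. By Lemma \ref{lm:proj},
\[
a=uv,\quad b=v^{-1}w,\qquad u\in\cH(uv),\quad v^{-1}\in\cH(v^{-1}w),\quad u\in\cH(uw).
\]
Let $r\ge1$. Take nonnegative functions $f,g$ supported in $\Ball(\id,r)$, and a nonnegative function $\phi$ supported in $\Ball(\id,2r)$. Then
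\[
\sum_{a,b}f(a)g(b)\phi(ab)\le\sum_{u,v,w}
\bigl[f(uv)\mathbf 1_{u\in\cH(uv)}\bigr]
\bigl[g(v^{-1}w)\mathbf 1_{v^{-1}\in\cH(v^{-1}w)}\bigr]
\bigl[\phi(uw)\mathbf 1_{u\in\cH(uw)}\bigr].
\]
The right-hand side is the trace of a product of three matrices, so it is at most the product of their Hilbert--Schmidt norms. The square of the first norm is $\sum_af(a)^2\,\#\cH(a)$, and similarly for the others. By Theorem \ref{th:count}, with $s=3p/2$ and some $D\ge1$,
\begin{equation}\label{eq:weakrd}
\|f*g\|_2\le Dr^s\|f\|_2\|g\|_2 .
\end{equation}

It remains to remove the restriction on $g$. Suppose that $f\ge0$ is symmetric. Applying (\ref{eq:weakrd}) to the successive convolution squares of $f$ gives
\[
\|f^{*2^j}\|_2^{2^{-j}}\le\|f\|_2\prod_{i\ge0}\bigl(D(2^ir)^s\bigr)^{2^{-i-1}}=D(2r)^s\|f\|_2 .
\]
As $j\to\infty$, the left-hand side tends to the norm of convolution by $f$ on $\ell^2(\G)$ \cite{Ke}. A general $f$ is dominated by the symmetric function $|f(x)|+|f(x^{-1})|$, whose $\ell^2$ norm is at most $2\|f\|_2$.
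\end{proof}

\subsection{The deviation inequality}

From here to the end of Section \ref{sec:diff}, $\mu$ ranges over a compact set $\mathcal K\subset\cP(S)$. The letters $C$ and $c$ denote positive constants that may depend on $\mathcal K$ and may change from line to line. Let $J=\max_{a\in S}|a|$.

We start from the bound
\begin{equation}\label{eq:decay}
\sup_{x\in\G}\mu^n(x)\le Ce^{-cn}.
\end{equation}
To check it, let $\kappa=\mu^N$, which charges $\id$. The products of elements of $S$ whose length is a multiple of $N$ form the subgroup generated by the support of $\kappa$. This subgroup has index at most $N$ in $\langle S\rangle$, so it is nonamenable. Kesten's theorem \cite{Ke2}, applied to the convolution of $\kappa$ with its reflection, shows that convolution by $\kappa$ has norm less than $1$ on $\ell^2(\G)$. This norm is continuous in $\mu$, and (\ref{eq:decay}) follows.

Summing (\ref{eq:decay}) over a ball, we find $c_1>0$ such that
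\begin{equation}\label{eq:speed}
\PP\bigl[|Z_n|\le c_1n\bigr]\le Ce^{-cn}.
\end{equation}
In particular, $h(\mu)$ and $\ell(\mu)$ are positive.

\begin{lm}\label{lm:point}
There is $c_2>0$ such that, for all $n\ge1$, $0\le r\le n$ and $z\in\G$,
\[
\PP\bigl[z\in\cH(\id,Z_n;0,r)\bigr]\le Cn^pe^{-c_2|z|}.
\]
The same holds with $Z_n^{-1}$ in place of $Z_n$.
\end{lm}

\begin{proof}
The event is empty unless $|z|\le6Jn$. We may therefore assume that $j:=\lfloor|z|/((K+1)J)\rfloor$ is at most $n$. We have $|Z_j|\le Jj$ and $d(z,Z_j)\ge KJj$. So the event implies that
\[
z\in\cH(Z_j,Z_n;Jj,r)=Z_j\,\cH(\id,Z_j^{-1}Z_n;Jj,r).
\]
The last set $\cH$ is independent of $Z_j$, and it has at most $Cn^p$ points by Theorem \ref{th:count}. Hence the probability is at most $Cn^p\sup_x\mu^j(x)$, and we apply (\ref{eq:decay}). The same proof works for the walk with increments $X_j^{-1}$.
\end{proof}

\begin{lm}\label{lm:contract}
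There is $\eta\in(0,1)$ with the following property. Let $L\ge1$ and $r\geq0$, and let $a<k<b$ be times such that $k-a$ and $b-k$ lie in $[L,8L]$. The probability that some geodesic from $\Ball(Z_a,\eta L)$ to $\Ball(Z_b,\eta L)$ misses $\Ball(Z_k,r)$ is at most
\[
CL^{2p}e^{-cr}+Ce^{-cL}.
\]
\end{lm}

\begin{proof}
Choose $\eta$ so that $K\eta\le c_1/3$ and $K\eta\log(2m+1)\le c_1c_2/4$. Translate $Z_k$ to $\id$. The points $U=Z_k^{-1}Z_a$ and $V=Z_k^{-1}Z_b$ are independent. By (\ref{eq:speed}), outside an event of probability $Ce^{-cL}$, the distances $|U|$, $|V|$ and $d(U,V)$ are all at least $c_1L$. We assume that this is so.

Write $W(y)=\cH(\id,y;0,\eta L)$. Suppose that a geodesic as in the statement exists, and let $z$ be a vertex of it that is nearest to $\id$. Then $|z|>r$. By Lemma \ref{lm:proj}, either $z\in W(U)$ or $d(z,U)<K\eta L$. The same alternative holds for $V$.

Suppose first that $z\in W(U)\cap W(V)$. Given $U$, there are at most $CL^p$ candidates for $z$. By Lemma \ref{lm:point}, this case has probability at most $CL^{2p}e^{-c_2r}$.

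Suppose next that $d(z,U)<K\eta L$. Then $|z|\ge c_1L/2$ and $d(z,V)\ge K\eta L$, so $z\in W(V)$. Conditioning on $U$ again, we see that this case has probability at most
\[
(2m+1)^{K\eta L}\,CL^pe^{-c_1c_2L/2}\le Ce^{-cL}.
\]
The case $d(z,V)<K\eta L$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dev}]
For $j\ge0$, let $a_j=k-2^j$ if $k\ge2^{j+1}$, and $a_j=0$ otherwise. Let $b_j=k+2^j$ if $n-k\ge2^{j+1}$, and $b_j=n$ otherwise. Let $E_j$ be the event that every geodesic from $\id$ to $Z_n$ passes within $\eta2^{j-1}$ of both $Z_{a_j}$ and $Z_{b_j}$. This event is certain for large $j$.

Let $j\ge1$ and $L=2^{j-1}$. If $a_{j-1}\ne0$, the times $a_j<a_{j-1}<b_j$ satisfy the assumption of Lemma \ref{lm:contract}. So do $a_j<b_{j-1}<b_j$ if $b_{j-1}\ne n$. On $E_j$, every geodesic from $\id$ to $Z_n$ contains a geodesic between $\Ball(Z_{a_j},\eta L)$ and $\Ball(Z_{b_j},\eta L)$. The lemma with $r=\eta L/2$ therefore gives
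\[
\PP[E_j\setminus E_{j-1}]\le Ce^{-c2^j}.
\]
Summing over the scales, we get $\PP[E_j^c]\le Ce^{-c2^j}$ for every $j$. On $E_j$, every geodesic from $\id$ to $Z_n$ passes within $(2J+1)2^j$ of $Z_k$.
\end{proof}

\subsection{The Poisson boundary}

We use Kaimanovich's ray criterion \cite[Theorem 5.5]{Ka}. For a finitely supported $\mu$, it reads as follows. Let $\xi$ be a measurable function of the increments, with values in a compact metrizable $\G$-space, such that $\xi=X_1\cdot(\xi\circ\theta)$ almost surely. Suppose that $d(Z_n,\pi_n(\xi))=o(n)$ almost surely, for some measurable maps $\pi_n$ with values in $\G$. Then the space, equipped with the law of $\xi$, is the Poisson boundary.

\begin{proof}[Proof of Theorem \ref{th:bdry}]
Apply Lemma \ref{lm:contract} with $a=0$, $L=k$ and $r=D\log k$, where $D$ is a large constant. By the Borel--Cantelli lemma, there is an almost surely finite random variable $k_0$ such that, for $k\ge k_0$ and $2k\le b\le4k$,
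\begin{equation}\label{eq:pass}
\text{every geodesic from $\Ball(\id,\eta k)$ to $\Ball(Z_b,\eta k)$ meets $\Ball(Z_k,D\log k)$.}
\end{equation}
We may also assume that $D\log(2k)\le\eta k$ for $k\ge k_0$.

Fix $x\in\G$ and let $k_1=\max(k_0,|x|/\eta)$. Let $k\ge k_1$ and $n\ge2k$. We claim that every geodesic from $x$ to $\Ball(Z_n,\eta n/4)$ meets $\Ball(Z_k,D\log k)$. To see this, choose $i$ with $2^{i+1}k\le n<2^{i+2}k$. Then apply (\ref{eq:pass}) at the times $2^ik,2^{i-1}k,\dots,k$ in turn, each time to an initial segment of the geodesic.

Consequently, a ray from $x$ follows the walk if and only if it meets $\Ball(Z_k,D\log k)$ for all $k\ge k_1$. For each $k$, this is a measurable condition on the walk and a finite initial segment of the ray. So these rays form a compact set, and $\xi_x$ is well defined and measurable provided the set is nonempty. It is nonempty because it contains every subsequential limit of geodesics from $x$ to $Z_n$.

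The property of following the walk is invariant under time shifts and equivariant under translations. Hence $\xi=X_1\cdot(\xi\circ\theta)$. Let $g$ be the ray from $\id$ with label $\xi_{\id}$. By Kingman's theorem, $|Z_n|/n\to\ell(\mu)$ almost surely, so $d(Z_n,g(\lfloor n\ell(\mu)\rfloor))=o(n)$. The ray criterion applies.
\end{proof}

\section{Proofs of Theorems \ref{th:clt}, \ref{th:diff} and \ref{th:cont}}

\subsection{Almost additivity}

Rapid decay makes the entropy almost additive. For earlier uses of rapid decay in the study of asymptotic entropy, see \cite{ALSW}.

\begin{lm}\label{lm:ent}
Let $U$ and $V$ be independent random elements of $\G$ with laws $\kappa$ and $\kappa'$. Assume that $|U|\le r$, and set
\[
\Psi:=\log\frac{(\kappa*\kappa')(UV)}{\kappa(U)\kappa'(V)}\ge0 .
\]
Then $\EE[e^{\Psi/2}]\le C(1+r)^s$ and $\EE[\Psi^2]^{1/2}\le C\log(2+r)$, where $C$ depends only on $\G$. In particular, if $H(\kappa')<\infty$, then
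\begin{equation}\label{eq:entadd}
H(\kappa*\kappa')\ge H(\kappa)+H(\kappa')-C\log(2+r).
\end{equation}
\end{lm}

\begin{proof}
We have $\EE[e^{\Psi/2}]=\langle\sqrt\kappa*\sqrt{\kappa'},\sqrt{\kappa*\kappa'}\rangle$, and the three square roots are unit vectors of $\ell^2(\G)$. The first bound is thus a case of Theorem \ref{th:rd}. By Markov's inequality, $\PP[\Psi>2\log(C(1+r)^s)+t]\le e^{-t/2}$, which gives the second. Finally, $\EE\Psi=H(\kappa)+H(\kappa')-H(\kappa*\kappa')$.
\end{proof}

Let $Q_n$ be either $|Z_n|$ or $-\log\mu^n(Z_n)$. For $a,b\ge1$, define the defect
\[
\Psi_{a,b}:=Q_a+Q_b\circ\theta^a-Q_{a+b}\ge0 .
\]
In both cases
\begin{equation}\label{eq:defect}
\EE[\Psi_{a,b}^2]^{1/2}\le C\log(a+b).
\end{equation}
For $|Z_n|$ this follows from Theorem \ref{th:dev}, since the defect is at most twice the distance from $Z_a$ to a geodesic joining $\id$ to $Z_{a+b}$. For $-\log\mu^n(Z_n)$ it is Lemma \ref{lm:ent}.

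The Green distance needs no separate treatment. Indeed $G\ge\mu^n$, and (\ref{eq:decay}) gives
\[
\EE\Bigl[\frac{G(Z_n)}{\mu^n(Z_n)}\Bigr]\le\sum_{j\ge0}\PP\bigl[|Z_j|\le Jn\bigr]
\le\sum_{j\ge0}\min\bigl(1,C(2m+1)^{Jn}e^{-cj}\bigr)\le Cn .
\]
By Markov's inequality again,
\begin{equation}\label{eq:green}
\EE\bigl[\bigl(d_G(\id,Z_n)+\log\mu^n(Z_n)\bigr)^2\bigr]^{1/2}\le C\log(n+1).
\end{equation}

\subsection{Central limit theorems and derivatives}\label{sec:diff}

We follow the dyadic decomposition of Mathieu and Sisto \cite{MS}, allowing the defects to grow as in (\ref{eq:defect}). Constants may now also depend on a bound for $|\nu|$.

\begin{proof}[Proof of the convergence in Theorem \ref{th:clt}]
By (\ref{eq:green}), it is enough to treat the first two choices of $Q_n$. We have $\EE Q_n/n-\EE Q_{2n}/(2n)=\EE\Psi_{n,n}/(2n)$. Summing this identity along $n,2n,4n,\dots$ gives
\[
0\le\EE Q_n-n\bar Q\le C\log(2n).
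\]
So we may center $Q_n$ at its mean.

Cut the time interval $[0,n]$ at the multiples of $2^i$. Let $U_i$ be the sum of $Q_{b-a}\circ\theta^a$ over the resulting pieces $[a,b]$. Then $U_i=Q_n$ when $2^i\ge n$. The difference $U_i-U_{i+1}$ is a sum of at most $n2^{-i}$ independent defects, each of $L^2$ norm at most $C(i+1)$. Hence
\begin{equation}\label{eq:approx}
\operatorname{Var}(Q_n-U_i)^{1/2}\le\delta_i\sqrt n,
\qquad\text{where }\ \delta_i:=C\sum_{j\ge i}(j+1)2^{-j/2}\longrightarrow0 .
\end{equation}
Taking $i=0$ shows in particular that $\operatorname{Var}(Q_n)\le Cn$.

Let $\Sigma_n$ be the covariance matrix of $n^{-1/2}(Q_n,M_n)$. For fixed $i$, the vector $(U_i,M_n)$ is, up to a bounded term, a sum of $\lfloor n2^{-i}\rfloor$ independent copies of $(Q_{2^i},M_{2^i})$. Once centered and divided by $\sqrt n$, it converges in law and in covariance to the Gaussian law with covariance $\Sigma_{2^i}$.

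By (\ref{eq:approx}), $\limsup_n\|\Sigma_n-\Sigma_{2^i}\|\le C\delta_i$. Therefore $\Sigma_n$ converges to a matrix $\Sigma$, and
\begin{equation}\label{eq:unif}
\|\Sigma-\Sigma_{2^i}\|\le C\delta_i .
\end{equation}
Letting $n$ and then $i$ tend to infinity in (\ref{eq:approx}) gives the convergence in law.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:diff}]
The function $f_n(\mu):=\frac1n\EE Q_n$ is smooth on $\cP(S)$. As observed in \cite{Ma}, differentiating the weight $\prod_j\mu_\lambda(X_j)$ of a trajectory produces the factor $M_n$. Thus
\[
\frac{d}{d\lambda}\Big|_{\lambda=0}f_n(\mu_\lambda)=\frac1n\EE[Q_nM_n].
\]
When $Q_n=-\log\mu^n(Z_n)$, the dependence of $Q_n$ on $\mu$ adds the term $-\frac1n\frac{d}{d\lambda}\sum_x\mu_\lambda^n(x)$, which is zero.

The right-hand side is the off-diagonal entry of $\Sigma_n$. The bound (\ref{eq:unif}) is uniform for $\mu\in\mathcal K$ and $|\nu|\le1$. So the gradients of the functions $f_{2^i}$ converge uniformly on compact subsets of $\cP(S)$. The limit of these functions, which is $\ell$ or $h$, is therefore $C^1$, and its derivative is $\lim_n\frac1n\EE[Q_nM_n]$. For the entropy, (\ref{eq:green}) and the Cauchy--Schwarz inequality allow us to replace $Q_n$ with $d_G(\id,Z_n)$.
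\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:clt}]
It remains to show that the variance is positive. Replacing $\mu$ with $\mu^N$ multiplies it by $N$, and the new support still generates a nonamenable subgroup. So we may assume that $\id\in S$.

Consider the curve $\mu_\lambda=(1-\lambda)\mu+\lambda\delta_{\id}$. For $\lambda\geq0$, $n$ steps of the $\mu_\lambda$-walk amount to a binomial number of steps of the $\mu$-walk. This number has mean $(1-\lambda)n$ and entropy at most $\log(n+1)$. Hence $\ell(\mu_\lambda)=(1-\lambda)\ell(\mu)$ and $h(\mu_\lambda)=(1-\lambda)h(\mu)$.

For the corresponding $\nu$, Theorem \ref{th:diff} gives $\frac1n\EE[Q_nM_n]\to-\bar Q\ne0$. By the Cauchy--Schwarz inequality, $\lim_n\frac1n\operatorname{Var}(Q_n)>0$.
\end{proof}

\subsection{Continuity of the entropy}

\begin{proof}[Proof of Theorem \ref{th:cont}]
The upper bound is well known \cite{AAV}, and we recall the argument. The quantity $nH(\mu_k)-H(\mu_k^n)$ is the conditional entropy of the increments given $Z_n$, and so is a sum of nonnegative terms. By Fatou's lemma, $\limsup_kH(\mu_k^n)\le H(\mu^n)$. Since $h(\mu)=\inf_nH(\mu^n)/n$, we get $\limsup_kh(\mu_k)\le h(\mu)$.

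For the lower bound, let $\kappa$ be a probability measure of finite entropy. Let $\kappa_R$ be $\kappa$ conditioned on $\Ball(\id,R)$, where $R$ is large. For an integer $a\geq1$, let $u(\kappa)=\kappa(\Ball(\id,R))^a$. This is the probability of the event $E$ that the first $a$ increments all have length at most $R$.

Condition on whether $E$ occurs. On $E$ we use (\ref{eq:entadd}), and on its complement the fact that convolution does not decrease entropy. By concavity of $H$,
\[
H(\kappa^{a+n})\ge H(\kappa^n)+u(\kappa)H(\kappa_R^a)-C\log(2+aR).
\]
Iterating, we get $a\,h(\kappa)\ge u(\kappa)H(\kappa_R^a)-C\log(2+aR)$. The right-hand side depends continuously on finitely many values of $\kappa$. Hence
\begin{equation}\label{eq:lower}
\liminf_k h(\mu_k)\ge\frac1a\,u(\mu)H(\mu_R^a)-\frac Ca\log(2+aR).
\end{equation}
On the other hand, for the walk driven by $\mu$, the same conditioning gives
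\begin{equation}\label{eq:upper}
h(\mu)\le\frac{H(\mu^a)}a\le\frac1a\,u(\mu)H(\mu_R^a)+\frac{\log2}a+\EE\bigl[-\log\mu(X_1);\,E^c\bigr].
\end{equation}
Here we bounded the entropy of $Z_a$ on $E^c$ by that of the increments, and used their exchangeability.

The moment assumption implies that $\PP[|X_1|>R]\log R\to0$. We can therefore choose $a=a(R)$ so that $(\log R)/a\to0$ and $a\,\PP[|X_1|>R]\to0$ as $R\to\infty$. Then $\PP[E^c]\to0$. Since $-\log\mu(X_1)$ is integrable, all the error terms in (\ref{eq:lower}) and (\ref{eq:upper}) tend to zero. Thus $\liminf_kh(\mu_k)\ge h(\mu)$.
\end{proof}

\end{document}
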